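\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\oo}{\mathfrak o}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bsl}{\backslash}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Non-escape of mass for all classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mass of Hecke cusp forms cannot escape into the cusps, for every adjoint group of type $A$, $B$, $C$ or $D$ over a number field. This includes the split orthogonal groups and the triality groups. The mass above logarithmic height $t$ decays exponentially in $t$, uniformly in the form. No bound towards the Ramanujan conjecture is used. The proof rests on a local inequality which prevents a Hecke eigenfunction from concentrating on one horosphere.
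\end{abstract}

\maketitle

\section{Introduction}

In 1994, Rudnick and Sarnak \cite{RS} conjectured that the mass of Laplace eigenfunctions on a negatively curved manifold becomes equidistributed as the eigenvalue grows. For Hecke--Maass forms on the modular surface, Lindenstrauss \cite{Lin} showed in 2006 that every limit measure is $c$ times the uniform probability measure, for some $0\le c\le1$. Since the surface is not compact, part of the mass might have disappeared into the cusp. Soundararajan \cite{Sou} excluded this in 2010, using the multiplicativity of the Fourier coefficients.

His argument was carried over to $SL_2$ over number fields by Zaman \cite{Zam}, and to a congruence quotient of hyperbolic $4$-space by de Faveri and Shem-Tov \cite{dFS}. Cohen, Li and Tao \cite{CLT} have recently studied escape of mass on general hyperbolic surfaces of finite area. In higher rank the question was raised by Silberman and Venkatesh \cite[\S6.3]{SV}, who noted that a subconvexity bound for Rankin--Selberg $L$-functions would control it in their setting. It is also a part of the equidistribution conjecture for holomorphic Siegel eigenforms \cite{CL}, \cite{JLS}. We know of no unconditional result in the literature which covers all Hecke cusp forms on a simple group of rational rank at least two. The problem is the following.

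\medskip
{\it Let $\phi_j$ be $L^2$-normalized Hecke cusp forms on a non-compact congruence quotient. Is every weak-$*$ limit of the measures $|\phi_j|^2dg$ a probability measure?}
\medskip

Theorem \ref{t:main} answers this for all groups of classical type, with a rate. It does not cover the types $E$, $F$ and $G$.

\subsection{Hecke operators and the horosphere inequality}\label{ss:local}

High in a cusp, an automorphic form may be treated as a function on $P(F)\bsl G(\A)$ for a parabolic subgroup $P$. There the Hecke operators act through a unitary representation of $P$, and they shift the height. We first describe this situation abstractly.

Let $k$ be a non-archimedean local field of characteristic zero, with integers $\oo$, uniformizer $\varpi$ and residue field $\Fq$, $q$ odd. Let $G$ be one of the split groups $GL_n$, $Sp_n$ ($n$ even) or $SO_n$ ($n\ge5$), and let $K=G(\oo)$. Let $P=MU$ be the standard parabolic subgroup which stabilizes a non-empty flag of proper non-zero subspaces, isotropic in the last two cases. For $SO_n$ we assume that if the flag contains a subspace of dimension $n/2$, then it contains nothing else. Let $W$ be the smallest member of the flag. Let $z$ be the element of the center of $M$ given by the scalar $\varpi$ in the factor $GL(W)$.

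Let $\tau$ be any unitary representation of $P(k)$ on a separable Hilbert space, and let $V$ be its space of $P(\oo)$-fixed vectors. Put $\deg x=\log_q\delta_P(x)$, where $\delta_P$ is the modulus character.

\begin{dfn}[{\bf Hecke operators on sequences}]
Let $x\in P(k)$ act on sequences $f=(f_i)_{i\in\Z}$ of vectors by $(xf)_i=\tau(x)f_{i+\deg x}$. For a dominant cocharacter $\mu$, define operators on sequences in $V$ by
$$T_\mu=q^{-\langle\rho,\mu\rangle}\sum_{x\in(K\varpi^\mu K\cap P)/P(\oo)}\delta_P(x)^{1/2}\,x,\qquad R=\int_{U(\oo)}uz\,du .$$
\end{dfn}

Here $\rho$ is half the sum of the positive roots and $U(\oo)$ has volume one. Let $\epsilon_i$ be the standard cocharacters. We use $\mu_1=-\epsilon_n$ for $GL_n$ and $\mu_1=\epsilon_1$ otherwise. For $SO_n$ we also use $\mu_2=\epsilon_1+\epsilon_2$. Let $\lambda_1,\lambda_2\in\C$, and let $w$ be the order of the Weyl group. Let $Q$ be a polynomial of degree at most $w$ whose largest coefficient has modulus one. Write $\mathcal D$ for the set of operators $T_{\mu_j}-\lambda_j$ and $Q(R)$. The group elements which occur in them have $|\deg x|\le d$, for an integer $d$ depending only on $n$.

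\begin{thm}[Horosphere inequality]\label{t:local}
There is a constant $C$, depending only on $n$, such that every sequence $f$ in $V$ satisfies
$$\|f_0\|^2\le C\sum_{0<|i|\le 2d}\|f_i\|^2+C\sum_{D\in\mathcal D}\sum_{|i|\le d}\|(Df)_i\|^2 .$$
\end{thm}

The point is that $C$ does not depend on $q$, $\tau$ or $\lambda_j$, although the norm of $T_\mu$ can be a large power of $q$. We write $T_\mu$ as a sum of commuting normal operators, which may be large, plus boundary terms. In most cases the boundary terms are bounded. The difficult case is that of a maximal isotropic subspace in $SO_n$. There the boundary term can have size $\sqrt q$, and it can also vanish, in which case $T_{\mu_1}$ gives no information.

\subsection{Non-escape of mass}

Let $F$ be a number field with adeles $\A$. We call a connected $F$-group $G$ {\it classical} if over $\overline F$ it is isomorphic to $PGL_n$ ($n\ge2$), to $Sp_n$, to $SO_n$ ($n\ge5$), or to the adjoint group of one of these. Every absolutely simple adjoint group of type $A$, $B$, $C$ or $D$ is classical. We assume that $G$ is isotropic over $F$.

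Fix a minimal parabolic $F$-subgroup $P_0$ and a maximal compact subgroup $K=\prod K_v$ with $G(\A)=P_0(\A)K$. Let $H_0:G(\A)\to\mathfrak a_0$ be the Iwasawa projection. Let $\Delta$ be the set of simple $F$-roots, with fundamental weights $\omega_\alpha$, and define $\rho^\vee\in\mathfrak a_0$ by $\alpha(\rho^\vee)=1$ for all $\alpha\in\Delta$.

\begin{dfn}[{\bf Height}]
For $g\in G(\A)$, put
$$h_\alpha(g)=\frac{\omega_\alpha(H_0(g))}{\omega_\alpha(\rho^\vee)},\qquad \hgt(g)=\max_{\alpha\in\Delta}\ \max_{\gamma\in G(F)}h_\alpha(\gamma g).$$
\end{dfn}

By reduction theory, the sets $\{\hgt\le t\}$ are relatively compact in $G(F)\bsl G(\A)$ and exhaust it. Call a finite place $v$ {\it good} if it is odd, $G$ splits over $F_v$, and $K_v$ is hyperspecial.

\begin{thm}[Non-escape of mass]\label{t:main}
Let $G$ be classical. There are $C,\delta>0$, depending only on $G$, $P_0$ and $K$, with the following property. Let $S$ be a finite set of places, and let $\phi\in L^2_{\rm cusp}(G(F)\bsl G(\A))$. Suppose that for every good $v\notin S$, the function $\phi$ is right $K_v$-invariant and is an eigenfunction of the spherical Hecke algebra of $G(F_v)$. Then for all $t\ge0$,
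$$\int_{\hgt(g)\ge t}|\phi(g)|^2\,dg\le C\,(1+|S|)\,e^{-\delta t}\,\|\phi\|_2^2 .$$
In particular, for a sequence of such functions with $\|\phi\|_2=1$ and $|S|$ bounded, every weak-$*$ limit of $|\phi|^2dg$ is a probability measure.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item Nothing is assumed at the archimedean places or at the places in $S$. The theorem applies to Maass forms, to their microlocal lifts, to holomorphic forms of growing weight, and to forms whose level is a growing prime power.
\item Apart from the use of Theorem \ref{t:local}, the global argument in \S\ref{s:proof} does not depend on the type of $G$. We have not been able to prove that local inequality for the exceptional groups.
\end{enumerate}
\end{rmk}

To deduce Theorem \ref{t:main} we average the local inequality over many places of nearly equal norm. The averages almost commute, and this allows an exponential weight to be inserted. The use of many primes, and of a height at which a weighted mass is maximal, comes from \cite{Sou}. The averaging is an operator form of the Tur\'an--Kubilius argument. Relations of the form $Q(R)\phi=0$ go back to Andrianov \cite{And}; see also \cite{Hey}. We use them to remove the vectors on which a large part of $U$ acts trivially, much as the operator of Lindenstrauss and Venkatesh \cite{LV} removes Eisenstein series. A counting bound related to Lemma \ref{l:boundary} is used in \cite{dFS}.

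Here are two special cases in classical language.

\begin{thm}\label{t:classical}
For each $n\ge2$ there are $C,\delta>0$ such that the following hold for all $T\ge1$.
\begin{enumerate}
\item An $L^2$-normalized Hecke--Maass cusp form for $SL(n,\Z)$ has mass at most $CT^{-\delta}$ on the set of unimodular lattices with a non-zero vector shorter than $1/T$.
\item An $L^2$-normalized holomorphic Siegel cuspidal Hecke eigenform of degree $n$, level one and any weight has Petersson mass at most $CT^{-\delta}$ on the part of the fundamental domain where $\det{\rm Im}\,Z\ge T$.
\end{enumerate}
\end{thm}

\section{Hecke operators and the horosphere inequality}

In this section the notation is that of \S\ref{ss:local}. Implied constants depend only on $n$, and $O(1)$ may denote an operator of bounded norm.

\subsection{Preliminaries}

If $p_i$ are orthogonal projections with $\sum p_i\le c$, then
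\begin{equation}\label{e:bessel}
\Big\|\sum p_i\xi_i\Big\|^2\le c\sum\|\xi_i\|^2 .
\end{equation}
Since $q$ is odd, we identify two-step nilpotent groups with their Lie algebras.

\begin{lem}\label{l:heis}
Let $E$ be a symplectic plane and $X$ a finite dimensional space over $\Fq$. Let $J=(X\otimes E)\times\Sym^2X$, with bracket $[x\otimes e,x'\otimes e']=\langle e,e'\rangle xx'$. In a unitary representation of $J$, let $p_J$ and $p_\ell$ be the projections onto the vectors fixed by $J$ and by $X\otimes\ell$, where $\ell$ is a line in $E$. Then $\sum_\ell(p_\ell-p_J)\le2$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:heis}]
We may assume that the representation $\pi$ is irreducible and non-trivial. First let $X=\Fq$. A non-trivial character of $E$ is trivial on exactly one line, so suppose that the central character $\chi$ is non-trivial. Then $\sum p_\ell=1+\Omega$, where $\Omega=q^{-1}\sum_{e\in E}\pi(e)$ is self-adjoint, and
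$$\Omega^2=q^{-2}\sum_{e'}\pi(e')\sum_e\chi(\langle e,e'\rangle/2)=1 .$$

For general $X$, there is an $x\in X$ such that $(x\otimes E)\times\Fq x^2$ has no fixed vector. Indeed, if the central character is non-trivial, it is non-trivial on some $\Fq x^2$, and otherwise $\pi$ is a non-trivial character. Now $p_\ell$ is at most the projection attached to $x\otimes\ell$, and the first case applies.
\end{proof}

Next let $E$ be a plane over $k$, and consider a unitary representation of $SL(E)$. Let $L'\subset L$ be lattices of index $q$, and let $\xi$ be fixed by $SL(L')$. Its translates under $SL(L)$ form a family of $q+1$ vectors $\xi_{L''}$, indexed by the sublattices $L''\subset L$ of index $q$. If $s_L$ is the projection onto the $SL(L)$-fixed vectors, then
\begin{equation}\label{e:Y}
\Big\|\sum\xi_{L''}\Big\|^2=(q+1)\langle Y\xi,\xi\rangle,\qquad Y=(q+1)s_{L'}s_Ls_{L'} .
\end{equation}
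We write $Y\le y$ or $Y\ge y$ if this holds on the $SL(L')$-fixed vectors for every $L'$. On an irreducible spherical representation with Satake parameter $a$, the operator $Y$ is the scalar $q(2+a+a^{-1})/(q+1)$. If this exceeds $4$, the representation is trivial or belongs to the complementary series. It then has a fixed vector for every lattice, with the same value of $Y$.

The next lemma is a variant of the temperedness criterion for $SL_2\ltimes k^2$; compare \cite[Ch.~V]{HT}.

\begin{lem}\label{l:jacobi}
Let $J=E\times k$ be the Heisenberg group. In a unitary representation of $SL(E)\ltimes J$ without non-zero $J$-fixed vectors, $Y\le8$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:jacobi}]
Let $p_L$ be the projection onto the vectors fixed by the group $L\times\langle L,L\rangle$. For $L'\subset L$ of index $q$, put
$$p_{L',L}=\sum_{j\in\Z}(p_{\varpi^jL'}-p_{\varpi^jL}).$$
The hypothesis gives $p_{L',L}+p_{\varpi L,L'}=1$. The $j$-th summand is at most $p_{\varpi^{j+1}L}-p_{\varpi^jL}$, and these projections are mutually orthogonal. So Lemma \ref{l:heis} gives $\sum_{L'}p_{L',L}\le2$.

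The group $SL(L')$ permutes the sublattices of index $q$ in $L'$ transitively, and $\varpi L$ is one of them. Hence $\|p_{\varpi L,L'}\xi_{L'}\|^2\le2\|\xi\|^2/(q+1)$. We use (\ref{e:bessel}) for the vectors $p_{L',L}\xi_{L'}$ and the triangle inequality for the rest. This gives $\|\sum\xi_{L'}\|\le2\sqrt{2(q+1)}\,\|\xi\|$.
\end{proof}

\subsection{Hecke operators of the Levi subgroup}

Let $\cV$ be the space of $M(\oo)$-fixed vectors in $\tau$. Let $\Pi$ be the projection onto the $U(\oo)$-fixed vectors, so that $V=\Pi\cV$. For a cocharacter $\nu$ with $M$-dominant conjugate $\nu^+$, put
$$A_\nu=q^{-\langle\rho_M,\nu^+\rangle}\sum_{g\in M(\oo)\varpi^\nu M(\oo)/M(\oo)}\tau(g).$$
The sum has $O(q^{2\langle\rho_M,\nu^+\rangle})$ terms, all of the same degree. The $A_\nu$ are commuting normal operators on $\cV$, and $A_\nu^*=A_{-\nu}$.

\begin{lem}\label{l:compress}
Let $\mu$ be $\mu_1$ or $\mu_2$. On $V$ we have, degree by degree,
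$$T_\mu=\sum_\nu\Pi A_\nu+O(1).$$
Here $\nu$ runs over the Weyl orbit of $\mu$ modulo the Weyl group of $M$, and the term $O(1)$ has degree zero.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:compress}]
The cocharacter $\mu$ is minuscule or quasi-minuscule. By Macdonald's formula \cite{Mac}, the Satake transform of $q^{-\langle\rho,\mu\rangle}1_{K\varpi^\mu K}$ is the orbit sum of $\mu$ plus a bounded constant.

Let $N_0$ be the standard maximal unipotent subgroup. It follows that $K\varpi^\mu K$ meets $N_0(k)\varpi^\nu K$ only if $\nu$ is zero or conjugate to $\mu$. For $\nu=0$ the intersection consists of $O(q^{\langle\rho,\mu\rangle})$ cosets. Otherwise it consists of $q^{\langle\rho,\mu+\nu\rangle}$ cosets, and so equals $N_0(\oo)\varpi^\nu K$.

By the Cartan decomposition of $M$, the cosets defining $T_\mu$ are therefore $O(q^{\langle\rho,\mu\rangle})$ cosets represented in $U(k)$, together with the $P(\oo)$-orbits of the $\varpi^\nu$. The former give the term $O(1)$. The orbit of $\varpi^\nu$ maps onto the $M(\oo)$-orbit, and the fibers are $U(\oo)$-orbits of size $\prod_\alpha q^{\max(0,\langle\alpha,\nu\rangle)}$, where $\alpha$ runs over the roots of $U$. Multiplying this size by $\delta_P^{1/2}(\varpi^\nu)$ gives
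$$\prod_\alpha q^{|\langle\alpha,\nu\rangle|/2}=q^{\langle\rho,\mu\rangle-\langle\rho_M,\nu^+\rangle}.$$
So the orbit contributes $\Pi A_\nu$.
\end{proof}

Let $N\subset U$ be the unipotent radical of the stabilizer of $W$. Then
$$N=(W\otimes W')\times Z .$$
For $GL_n$ we have $W'=(k^n/W)^*$ and $Z=0$. Otherwise $W'=W^\perp/W$, and the central subgroup $Z$ is $\Sym^2W$ for $Sp_n$ and $\wedge^2W$ for $SO_n$. Put $r=\dim W$ and $m=\dim W'$. Let $L_0\subset W$ and $\Lambda\subset W'$ be the standard lattices.

A lattice $L\subset W$ determines a lattice $Z_L\subset Z$ and a group $N_L=(L\otimes\Lambda)\times Z_L$. Let $e_L$ be the projection onto the $N_L$-fixed vectors. We identify characters of $Z$ with symmetric or alternating forms $\psi$ on $W$, so that $\psi$ is trivial on $Z_L$ exactly when it is integral on $L$. The {\it support} of a vector means the set of $\psi$ which carries its spectral measure.

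For integers $b\le2a$, let $e_{a,b}$ be the projection onto the vectors fixed by
$$(\varpi^aL_0\otimes\Lambda)\times\varpi^bZ_{L_0}.$$
We also allow $a=\infty$, and write $c_b=e_{\infty,b}$. These projections act on $\cV$, and
\begin{equation}\label{e:scale}
\tau(z)\,e_{a,b}\,\tau(z)^{-1}=e_{a+1,b+2}.
\end{equation}
A statement which involves only the $c_b$ will be proved for $b=0$. The general case follows on replacing $\psi$ by $\varpi^b\psi$.

For $f\in\cV$ and $g\in GL(W)$, write $f_{gL_0}=\tau(g)f$. Put $A=A_{-\epsilon_1}$ and, if $r\ge2$, $A_2=A_{-\epsilon_1-\epsilon_2}$. Then
$$A^*f=q^{-(r-1)/2}\sum_{L_0/L\cong\Fq}f_L,\qquad A_2^*f=q^{-(r-2)}\sum_{L_0/L'\cong\Fq^2}f_{L'} .$$
The operators $A$ and $A_2$ are the corresponding sums over lattices containing $L_0$. Hence they preserve $V$ and the range of every $e_{a,b}$. In particular,
\begin{equation}\label{e:comm}
[A^*,e]=(1-e)A^*e\qquad\text{for }e=e_{a,b}.
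\end{equation}

\subsection{Boundary terms}

The assumption $n\ge5$ is not used in this subsection.

Suppose first that $G$ is orthogonal. The group $GL(W)$ has finitely many orbits of alternating forms. By Mackey's theorem \cite{Mackey}, the restriction of $\tau$ to $GL(W)N$ is a finite sum of representations induced from unitary representations $\sigma_\psi$ of $H_\psi N$. Here $H_\psi$ is the stabilizer of $\psi$, and $Z$ acts by $\psi$. In the induced model, a vector $f\in\cV$ is an $H_\psi$-equivariant function on lattices, with values in $\sigma_\psi$. The projection $c_0$ restricts it to the lattices on which $\psi$ is integral.

Suppose that $\psi$ is not integral on $L_1$, but is integral on some sublattice of index $q$. Then $\varpi\psi$ is integral on $L_1$, and its reduction has rank two. So $L_1=L_E\perp L_2$, where $L_E$ spans a non-degenerate plane $E$ and $\psi$ is integral on $L_2$. The sublattices of index $q$ on which $\psi$ is integral are the $q+1$ which contain $L_2$. They are permuted by $SL(L_E)$, where $SL(E)\subset H_\psi$ acts trivially on $E^\perp$. Modular characters are trivial on $SL(E)$. We apply (\ref{e:Y}) at each $L_1$ and integrate. If $y_1\le Y\le y_2$ on $\sigma_\psi|_{SL(E)}$ for all $\psi$ and $E$, we obtain, for $f\in c_b\cV$,
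\begin{equation}\label{e:mackey}
y_1\,\Gamma\le\|(1-c_b)A^*f\|^2\le y_2\,\Gamma,\qquad \Gamma=q^{1-r}\sum_{L_0/L\cong\Fq}\|(1-c_b)f_L\|^2 .
\end{equation}
We call $\tau$ {\it tame} if $Y\le16$ for all $\psi$ and $E$.

\begin{lem}\label{l:split}
Let $G$ be orthogonal. If $m\ge1$, then $\tau$ is tame. If $m=0$, then $\tau$ is an orthogonal sum of subrepresentations, each of which is either tame, or satisfies $\gamma^2\le Y\le4\gamma^2$ for all $\psi$ and $E$, with some constant $\gamma\ge1$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:split}]
If $m\ge1$, choose an anisotropic $x\in W'$. The center of the Heisenberg group $(E\otimes x)\times\wedge^2E$ acts on $\sigma_\psi$ by a non-trivial character, so Lemma \ref{l:jacobi} applies.

If $m=0$, then $P=GL(W)Z$, and it suffices to decompose each $\sigma_\psi$ under $H_\psi$. There is nothing to do for $\psi=0$. Otherwise let $W_0$ be the radical of $\psi$.

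Suppose that $\psi$ has rank two. The normal subgroup $B=\Hom(W/W_0,W_0)$ of $H_\psi$ is a sum of copies of $E$ as an $SL(E)$-module. The orthogonal complement of $\sigma_\psi^B$ is a sum of $SL(E)B$-stable subspaces, on each of which one of these copies has no fixed vector. Lemma \ref{l:jacobi} gives $Y\le8$ there. On $\sigma_\psi^B$, all the groups $SL(E)$ act through one representation of $SL(W/W_0)$, which commutes with $GL(W_0)$. We decompose it over the unitary dual of $SL_2(k)$ into the parts with $4^j<Y\le4^{j+1}$ for $j\ge2$, and the remaining part.

Suppose that $\psi$ has rank at least four. Let $H^+$ be the normal subgroup of $H_\psi$ which acts trivially on $W_0$. On the $H^+$-fixed vectors we have $Y=q+1$. Given $E$, choose a complement $W_1\supset E$ of $W_0$, so that $H^+=Sp(W_1)\ltimes\Hom(W_1,W_0)$. By Mautner's lemma, a vector fixed by $Sp(W_1)$ is fixed by $H^+$. By the Howe--Moore theorem \cite{HM}, the same is true of a vector fixed by an unbounded subgroup of $Sp(W_1)$. Now $Sp(W_1)$ contains $Sp_4(k)$, and hence a group $SL(E)\ltimes J$ as in Lemma \ref{l:jacobi}. So $Y\le8$ on the complement of the $H^+$-fixed vectors.
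\end{proof}

The inequality of Theorem \ref{t:local} adds over orthogonal sums. From now on we assume that $\tau$ is one of the summands in Lemma \ref{l:split}. We put $\gamma=1$ if $\tau$ is tame or if $G$ is not orthogonal.

\begin{lem}\label{l:boundary}
We have $\|(1-e_{a,b})A^*e_{a,b}\|\ll\gamma$ for all $a,b$. We also have $\|(1-\Pi)A_\nu\Pi\|\ll\gamma$ for all $\nu=\pm\epsilon_i$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:boundary}]
Let $f\in e_{a,b}\cV$, and write $1-e_{a,b}=(c_b-e_{a,b})+(1-c_b)$. On the range of $c_b$, the group defining $e_{a,b}$ acts through its abelian quotient $\varpi^aL_0\otimes\Lambda$. The vector $c_bf_L$ is fixed by $\varpi^aL\otimes\Lambda$. Two distinct sublattices of index $q$ span $L_0$, so
\begin{equation}\label{e:orth}
\text{the vectors }(c_b-e_{a,b})f_L\text{ are mutually orthogonal.}
\end{equation}
This bounds the first part. For orthogonal $G$, the second part is bounded by (\ref{e:mackey}).

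For symplectic $G$, take $b=0$. We claim that a form $\psi$ which is not integral on $L_0$ is integral on at most two of the $L$. If it is integral on two, then $\varpi\psi$ is integral on $L_0$, and its reduction is a non-zero quadratic form. Such a form vanishes on at most two hyperplanes. So (\ref{e:bessel}) applies with $c=2$. This proves the first assertion.

For the second, write $U=N\rtimes U'$. Here $U'$ is the unipotent radical of a parabolic subgroup of the classical group $G'$ of $W'$. Accordingly $\Pi=e_{0,0}\Pi'$, and $\Pi'$ commutes with $GL(W)$. If $i\le r$, the assertion follows from the first one and from $AV\subset V$.

Let $i>r$, and write $1-\Pi=(1-e_{0,0})+e_{0,0}(1-\Pi')$. The second term vanishes if $U'$ is trivial, and is otherwise handled by induction on $n$. Our assumption on the flag ensures that only the tame case occurs for $G'$.

For the first term, the elements $g\in G'$ in the sum defining $A_\nu$ give distinct lattices $g\Lambda$. The lattice $\Lambda^-=\Lambda\cap g\Lambda$ has index $1$ or $q$ in $\Lambda$. For $f\in V$, the vector $\tau(g)f$ is fixed by $(L_0\otimes\Lambda^-)\times Z_{L_0}$. So $(1-e_{0,0})\tau(g)f$ vanishes if $\Lambda^-=\Lambda$. As in (\ref{e:orth}), these vectors are orthogonal for distinct $\Lambda^-$. Unless $G$ is symplectic, a given $\Lambda^-\ne\Lambda$ comes from only one $g$, and we are done.

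In the symplectic case, let $\Lambda^+$ be the dual of $\Lambda^-$. The lattices $\Lambda$ and $g\Lambda$ correspond to distinct lines in $\Lambda^+/\Lambda^-$. The quotient of $J=(L_0\otimes\Lambda^+)\times\varpi^{-1}Z_{L_0}$ by $(L_0\otimes\Lambda^-)\times Z_{L_0}$ is a group as in Lemma \ref{l:heis}. The operator $1-e_{0,0}$ kills the $J$-fixed vectors. So (\ref{e:bessel}) applies, with $c=2$, to the sum over those $g$ which give $\Lambda^-$.
\end{proof}

\subsection{Lower bounds and the second Hecke operator}

The following estimates say that a vector almost killed by $A^*$ or $A_2^*$ is almost fixed by a larger subgroup of $N$.

\begin{lem}\label{l:lower}
\begin{enumerate}
\item Let $G$ be symplectic, or let $G$ be orthogonal and $\tau$ not tame. For $f\in c_b\cV$ we have $\gamma\|(1-c_{b-1})f\|\ll\|A^*f\|$.
\item Let $G$ be orthogonal and $m\ge2$. For $f\in e_{0,0}\cV$ we have $\|(1-c_{-1})f\|\ll\|A^*f\|$.
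\item Let $G$ be orthogonal and $r\ge2$. For $f\in c_b\cV$ we have $\|(1-c_{b-1})f\|\asymp\|(1-c_{b+1})A_2^*f\|$.
\item Let $m\ge1$. For $f\in e_{0,-1}\cV$ we have $\|(1-e_{-1,-2})f\|\ll\|A^*f\|$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:lower}]
Let $p_L$ be a family of projections which depends equivariantly on the lattice $L$. Since $f$ is fixed by $GL(L_0)$, we have
\begin{equation}\label{e:average}
\|p_{L_0}f_L\|=\|p_{L^+}f\|
\end{equation}
whenever the pair $(L^+,L_0)$ is conjugate to $(L_0,L)$. We may therefore average over $L^+$. We take $b=0$. Then $(1-c_{-1})f$ is the part of $f$ supported on forms whose reduction $\bar\psi$ on $L_0/\varpi L_0$ is non-zero.

(1) Let $G$ be symplectic. If $\psi$ is integral on two sublattices of index $q$, then $\varpi\psi$ is integral on $L_0$. So the vectors $(1-c_1)f_L$ are orthogonal. By (\ref{e:average}), $\|A^*f\|^2$ is at least the mass of $f$ on those $\psi$ for which $\varpi\psi$ is not integral on $L^+=L_0+\varpi^{-1}\oo x$, for any primitive $x\in L_0$. This condition reads $\bar\psi(x,x)\ne0$. If $\bar\psi\ne0$, it holds for a proportion $\gg1$ of the lines.

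For orthogonal $G$ we use (\ref{e:mackey}). An integral form $\psi$ fails to be integral on $L^+$ exactly when $x$ is outside the radical of $\bar\psi$. So averaging gives $\Gamma\gg\|(1-c_{-1})f\|^2$.

(2) It now suffices to show that $\|(1-c_0)A^*f\|^2\gg\Gamma$. Fix a non-trivial character of $Z_{L_0}$ which occurs in some $f_L$. It corresponds to an alternating form of rank two on $L_0/\varpi L_0$. Let $E$ be a complement of the radical. The character occurs only in the $q+1$ vectors $f_L$ for which $L/\varpi L_0$ is the sum of the radical and a line $\ell\subset E$.

Choose a hyperbolic pair $x,x'$ in $\Lambda$. On the corresponding isotypic part of the range of $e_{1,1}$, the finite Heisenberg group generated by $E\otimes x$ and $E\otimes x'$ acts by a multiple of its Schr\"odinger representation $\C[E]$. The component of $f_L$ is fixed by $\ell\otimes x$ and $\ell\otimes x'$, so it has the form $1_\ell\otimes\xi_\ell$. The required bound follows from
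$$\Big\|\sum_\ell1_\ell\otimes\xi_\ell\Big\|^2\ge(q-1)\sum_\ell\|\xi_\ell\|^2=\Big(1-\frac1q\Big)\sum_\ell\|1_\ell\otimes\xi_\ell\|^2 .$$

(3) Suppose that $\psi$ is integral on $L'$ and that $\varpi\psi$ is not integral on $L_0$. Then $L'/\varpi L_0$ is the radical of the reduction of $\varpi^2\psi$. So the vectors $(1-c_1)f_{L'}$ are orthogonal, and there are $\asymp q^{2(r-2)}$ of them. By (\ref{e:average}), the squared norm of each is the mass of $f$ on those $\psi$ for which a given plane in $L_0/\varpi L_0$ is not isotropic. The proportion of such planes is $\gg1$ if $\bar\psi\ne0$, and is zero otherwise.

(4) The vector $f_L$ is supported on forms with $\psi(L,L)\subset\varpi\oo$, and these satisfy $\psi(L,L_0)\subset\oo$. If this holds for two distinct $L$, then $\psi$ is integral on $L_0$. Together with (\ref{e:orth}), this shows that the vectors $(1-e_{0,0})f_L$ are orthogonal. By (\ref{e:average}),
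$$\|(1-e_{L^+})f\|\le\|A^*f\|$$
for every $L^+\supset L_0$ of index $q$.

Every element $u$ of $N_{\varpi^{-1}L_0}$ is a product of $O(1)$ elements of the groups $N_{L^+}$. This is clear modulo $Z$. In the symplectic case, $\varpi^{-2}Z_{L_0}$ is spanned by $O(1)$ squares $\varpi^{-2}x^2$. In the orthogonal case, its elements are products of $O(1)$ commutators, since $m\ge1$. Hence $\|\tau(u)f-f\|\ll\|A^*f\|$, and we average over $u$.
\end{proof}

The boundary term of $A_2^*$ need not be bounded. However, its large part is divisible by $A^*$ on the left.

\begin{lem}\label{l:second}
Let $G$ be orthogonal, $m\le1$, and $\tau$ tame. Let $e$ be $\Pi$ or any $c_b$, and put $C_e=(1-e)A^*e$. Then
$$(1-e)A_2^*e=A^*C_e+O(1).$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:second}]
First let $e=c_0$ and $f\in c_0\cV$. By Lemma \ref{l:lower} (3), the operator $(1-c_1)A_2^*c_0$ is bounded. We have $C_e=(c_1-c_0)C_e$. By (\ref{e:comm}) and Lemma \ref{l:boundary}, the commutator of $A^*$ with $c_1-c_0$ is bounded. So it suffices to bound
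$$\xi=(c_1-c_0)(A_2^*-A^*C_e)f .$$
This vector is supported on forms $\psi$ for which $\varpi\psi$ is integral on $L_0$, with non-zero reduction $\beta$.

The vector $q^{r-1}A^*C_ef$ is a sum over chains $L'\subset L\subset L_0$ with both indices equal to $q$. Each term is the part of $f_{L'}$ supported on forms which are not integral on $L$. If $L_0/L'$ is cyclic, then $L=L'+\varpi L_0$, and $c_1$ kills this term. Hence
$$\xi=q^{1-r}\sum_{L_0/L'\cong\Fq^2}(n_{L'}-1)(c_1-c_0)f_{L'} .$$
Here $n_{L'}$ is multiplication by the function of $\psi$ which counts the intermediate lattices $L$ on which $\psi$ is integral.

On the support of a term, $\beta$ vanishes on $L'/\varpi L_0$, so it has rank two or four. In rank two, $n_{L'}=1$ unless $L'/\varpi L_0$ is the radical, in which case $n_{L'}=q+1$. In rank four, $n_{L'}=0$, and a given $\beta$ allows $O(q^3)$ lattices $L'$. Let $p_{L_0}$ be the projection onto the forms with $\beta$ of rank four. By Cauchy--Schwarz,
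$$\|\xi\|^2\ll q^{2-2r}\sum_{L'}\left(q^2\|f\|^2+q^3\|p_{L_0}f_{L'}\|^2\right).$$

We apply (\ref{e:average}), where $L^+$ now corresponds to a plane in $L_0/\varpi L_0$. Let $\psi$ be integral on $L_0$. If $\bar\psi=0$, the reduction of $\varpi\psi$ on $L^+$ has rank at most two. If $\bar\psi\ne0$, then $\varpi\psi$ is integral on $L^+$ only if the plane is isotropic, which happens for a proportion $O(1/q)$ of the planes. So $\|p_{L_0}f_{L'}\|^2\ll\|f\|^2/q$. There are $O(q^{2r-4})$ lattices $L'$, and we get $\|\xi\|\ll\|f\|$. This proves the lemma for the $c_b$, and hence for $\Pi$ if $m=0$.

Now let $m=1$ and $e=\Pi$. What we have proved gives
$$(1-c_0)A_2^*\Pi=A^*(1-c_0)C_e+O(1).$$
The remaining part is $(c_0-\Pi)A_2^*\Pi=(e_{1,0}-\Pi)A_2^*\Pi$. On the range of $e_{1,0}-\Pi$, the group $N_{L_0}$ acts by non-trivial characters of $L_0/\varpi L_0$. For $f\in V$ we have
$$q^{r-1}A^*C_ef=\sum_{L'\subset L\subset L_0}(1-e_L)f_{L'} .$$
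As before, $e_{1,0}$ kills the terms with $L_0/L'$ cyclic. If $L_0/L'\cong\Fq^2$, a non-trivial character of this quotient is trivial on exactly one of the $q+1$ lattices $L$. Therefore
$$(e_{1,0}-\Pi)A_2^*\Pi=(e_{1,0}-\Pi)A^*C_e=A^*c_0C_e+O(1),$$
where the last step uses (\ref{e:comm}) and Lemma \ref{l:boundary} again. We add the two parts.
\end{proof}

\subsection{Proof of Theorem \ref{t:local}}

The large normal operators are dealt with by a spectral cutoff.

\begin{lem}\label{l:cutoff}
Let $B_j$, $|j|\le d$, be commuting normal operators, and let $0<\eta\le1$. Suppose that $\|f_i\|\le\eta^2$ for $0<|i|\le2d$. Suppose that the vectors $g_i=\sum_jB_jf_{i+j}$ satisfy $\|g_i\|\ll\gamma$ for $|i|\le d$, and $\|g_{-j_0}\|\ll\gamma\eta^2$ for some $|j_0|\le d$. Let $\chi$ be the spectral projection of $\Sigma=\sum B_j^*B_j$ for $[0,\gamma^2\eta^{-2}]$. Then
$$\|f_0-\chi f_0\|\ll\eta,\qquad\|B_{j_0}\chi f_0\|\ll\gamma\eta .$$
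\end{lem}

\begin{proof}[Proof of Lemma \ref{l:cutoff}]
We have $B_jf_0=g_{-j}-\sum_{l\ne j}B_lf_{l-j}$. For the second bound, take $j=j_0$ and apply $\chi$. For the first, apply $(1-\chi)\Sigma^{-1}B_j^*$ and sum over $j$. This operator has norm at most $\eta/\gamma$, and its product with $B_l$ has norm at most one.
\end{proof}

Suppose that $\|f_0\|=1$, and that all the vectors on the right side of Theorem \ref{t:local} have norm at most $\eta^2$. It suffices to reach a contradiction when $\eta$ is small in terms of $n$.

Let $B_j$ be the part of degree $j$ of $\sum_\nu A_\nu-\lambda_1$, with $\nu$ as in Lemma \ref{l:compress} for $\mu_1$. By Lemmas \ref{l:compress} and \ref{l:boundary}, it differs on $V$ from the part of degree $j$ of $T_{\mu_1}-\lambda_1$ by $O(\gamma)$. In the largest degree $j_0>0$ we have $B_{j_0}=A$. There the difference is zero, because $A$ preserves $V$. So Lemma \ref{l:cutoff} applies. It gives a vector $x\in\cV$ with
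\begin{equation}\label{e:x}
\|x-f_0\|\ll\eta,\qquad\|Ax\|\ll\gamma\eta .
\end{equation}

In the situation of Lemma \ref{l:second}, we can arrange in addition that
\begin{equation}\label{e:x2}
\|A_2x\|\ll\eta .
\end{equation}
To see this, let $\chi_1$ be the spectral projection of $A^*A$ for $[0,1]$. By (\ref{e:x}), both $f_0-\chi_1f_0$ and $A\chi_1f_0$ are $O(\eta)$. For $\mu_2$, the sum $\sum A_\nu$ equals $A_2+A^*A+A_2^*$ up to an additive scalar. Since $A$ and $A_2$ preserve $V$, we have
$$(1-\Pi)A_2\Pi=0,\qquad(1-\Pi)A^*A\Pi=(1-\Pi)AC_\Pi=AC_\Pi-C_\Pi^*C_\Pi .$$
With Lemma \ref{l:second}, this shows that all the boundary terms become bounded after multiplication by $\chi_1$ on the left. The one of largest degree vanishes. So Lemma \ref{l:cutoff} applies to the sequence $(\chi_1f_i)$ and the parts of $\sum A_\nu-\lambda_2$. The vector $x=\chi\chi_1f_0$ satisfies both (\ref{e:x}) and (\ref{e:x2}).

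Call a projection $e=e_{a,b}$ {\it admissible} if $\|(1-e)x\|\ll\eta$. The inductions below have $O(1)$ steps, so the implied constants remain bounded. The projections $e_{0,0}$ and $c_0$ are admissible. If $e$ is admissible, then
$$Aex=eAx-eA(1-e)x ,$$
and $eA(1-e)$ has norm $O(\gamma)$ by Lemma \ref{l:boundary}. Since $A$ is normal,
\begin{equation}\label{e:step}
\|A^*ex\|=\|Aex\|\ll\gamma\eta .
\end{equation}

In the situation of Lemma \ref{l:lower} (1), it follows that $c_{b-1}$ is admissible whenever $c_b$ is. The same holds in the situation of Lemma \ref{l:second}. Indeed, for $e=c_b$ we have $C_e^*Ae=0$, so that lemma gives
$$A_2ex=eA_2x-eA_2(1-e)x=eA_2x-C_e^*Ax+O(\|(1-e)x\|)=O(\eta).$$
We then apply Lemma \ref{l:lower} (3).

Unless $Z=0$, the only remaining case is that of orthogonal $G$ with $m\ge2$. There (\ref{e:step}), Lemma \ref{l:lower} (2) and (\ref{e:scale}) show that $c_{-2j-1}$ is admissible whenever $e_{-j,-2j}$ is.

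We conclude that $e_{-j,-2j}$ is admissible for $0\le j\le w$. If $m=0$, it equals $c_{-2j}$. If $m\ge1$, we use induction. When $e_{-j,-2j}$ is admissible, so is $e_{-j,-2j-1}=e_{-j,-2j}\,c_{-2j-1}$. Then $e_{-j-1,-2j-2}$ is admissible by (\ref{e:step}), Lemma \ref{l:lower} (4) and (\ref{e:scale}).

On $V$, the operator $R^j$ is the contraction $\Pi\tau(z^j)$, and it has degree $j\deg z$, where $\deg z\ne0$. By admissibility,
$$\|\Pi\tau(z^j)f_0\|=\|e_{-j,-2j}f_0\|\ge1-O(\eta)\qquad(0\le j\le w).$$
Choose $j$ so that the $j$-th coefficient of $Q$ has modulus one. In the entry of $Q(R)f$ with index $-j\deg z$, the vector $f_0$ occurs only through $R^j$. Hence $\|\Pi\tau(z^j)f_0\|\ll\eta^2$. This is a contradiction for small $\eta$. \qed

\section{Proof}\label{s:proof}

\subsection{Proof of Theorem \ref{t:main}}

We return to the global notation. Implied constants may depend on $G$, $P_0$ and $K$. For $\alpha\in\Delta$, let $P_\alpha$ be the corresponding maximal parabolic $F$-subgroup. The first lemma singles out one cusp.

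\begin{lem}\label{l:reduction}
There is $0<c<1/2$ such that, for large $t$ and every $\alpha$, the set
$$\Omega_\alpha=\{g\in P_\alpha(F)\bsl G(\A):\ h_\alpha(g)\ge(1-c)t,\ \ \hgt(g)\le(1+c)t\}$$
maps injectively to $G(F)\bsl G(\A)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:reduction}]
We use two facts from reduction theory \cite{God}, \cite[I.2]{MW}, with suitable constants $C_0$ and $C_1$. First, every class in $P_\alpha(F)\bsl G(\A)$ has a representative $g$ with $\beta(H_0(g))\ge-C_0$ for all simple $\beta\ne\alpha$. Second, suppose that $g$ and $\gamma g$, with $\gamma\in G(F)$, satisfy this inequality for all simple $\beta$, and that $\alpha(H_0(g))\ge C_1$. Then $\gamma\in P_\alpha(F)$.

Write $\alpha\circ H_0=\sum_\beta a_\beta h_\beta$. Then $a_\alpha>0$, $a_\beta\le0$ for $\beta\ne\alpha$, and $\sum a_\beta=1$. So any representative of a point of $\Omega_\alpha$ satisfies
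$$\alpha(H_0(g))\ge\Big(1-c\sum|a_\beta|\Big)t\ge t/2$$
if $c$ is small. The two facts now give the lemma.
\end{proof}

The second lemma inserts the exponential weight.

\begin{lem}\label{l:averaging}
Let $\cQ$ be a finite set, and let $X_{v,j}$, for $v\in\cQ$ and $|j|\le B$, be operators on a Hilbert space with $\|X_{v,j}\|\le C_2$ and $X_{v,0}=1$. Assume that $X_{v,j}$ commutes with $X_{v',l}$ and $X_{v',l}^*$ whenever $v\ne v'$. Let $\theta\ge1$, and assume that $\theta^{4B}/|\cQ|$ is sufficiently small in terms of $B$ and $C_2$. Suppose that
$$\Big\|\sum_jX_{v,j}u_{i+j}\Big\|\le\varepsilon\qquad(v\in\cQ,\ |i|\le B).$$
Then
$$\|u_0\|\ll_B\ \theta^B\varepsilon+\sum_{0<|i|\le2B}\theta^i\|u_i\| .$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:averaging}]
Put $X_j=\theta^{-j}|\cQ|^{-1}\sum_vX_{v,j}$ and $\Sigma=\sum X_j^*X_j\ge1$. Any two of the operators $X_j$, $X_l^*$ have a commutator of norm $O(\theta^{2B}/|\cQ|)$. Hence
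$$\Big\|\Sigma^2-\sum_{j,l}(X_j^*X_l)(X_j^*X_l)^*\Big\|\le1$$
under our assumption. It follows that $(X_j^*X_l)(X_j^*X_l)^*\le2\Sigma^2$, so $\|\Sigma^{-1}X_j^*X_l\|\le\sqrt2$. This includes the case $l=0$, where $X_0=1$.

Averaging the hypothesis with $i=-j$ gives
$$X_ju_0=-\sum_{l\ne j}X_l\,\theta^{l-j}u_{l-j}+O(\theta^B\varepsilon).$$
We apply $\Sigma^{-1}X_j^*$ and sum over $j$.
\end{proof}

\subsubsection*{The extremal height}
The space $L^2_{\rm cusp}$ is a Hilbert sum of irreducible representations. So $\phi$ is an $L^2$-limit of $K$-finite cusp forms with the same invariance and the same Hecke eigenvalues. We may therefore assume that $\phi$ is a rapidly decreasing cusp form with $\|\phi\|_2=1$. Then
$$I(t)=\int_{\hgt(g)\ge t}|\phi(g)|^2\,dg$$
is upper semicontinuous and decays faster than any exponential.

Let $0<\delta<1$ be a small constant, to be fixed below. Let $t\ge1$ be a point at which $e^{2\delta(t-\sqrt t)}I(t)$ is maximal. We may assume that $I(t)>0$. We claim that
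\begin{equation}\label{e:claim}
t\le C_3\log(2+|S|)
\end{equation}
for some constant $C_3$. Since $I\le1$, this gives $I(t')\ll(2+|S|)^{2\delta C_3}e^{-\delta t'}$ for all $t'\ge0$. Interpolating with the bound $I(t')\le1$ then gives the theorem, with a smaller exponent.

Suppose that (\ref{e:claim}) fails, with $C_3$ large. Rescale $\phi$ so that $I(t)=1$, and put $\kappa=\delta(1-\frac1{2\sqrt t})$. By maximality and the convexity of $-\sqrt t$,
\begin{equation}\label{e:extremal}
I(t+y)^{1/2}\le\exp\Big(-\kappa y-\frac{\delta y^2}{16\,t^{3/2}}\Big)\qquad(|y|\le t/2).
\end{equation}
In particular $I(t+1/\delta)\le1/2$. So there is an $\alpha\in\Delta$ such that $|\phi|^2$ has integral at least $1/(2|\Delta|)$ over
\begin{equation}\label{e:center}
\{g\in P_\alpha(F)\bsl G(\A):\ t\le h_\alpha(g)=\hgt(g)\le t+1/\delta\}.
\end{equation}
Write $P=P_\alpha=MU$ and $h=h_\alpha$. On $P(\A)$ we have $h=c_\alpha\log\delta_P$, with a constant $c_\alpha>0$.

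\subsubsection*{The places}
Put $x=e^{\epsilon t}$, where the constant $\epsilon>0$ is small in terms of $\delta$. By the prime ideal theorem for a splitting field of $G$, there are $\gg x/\log x$ good places with norm $q_v\in[x,2x]$. As $C_3$ is large, most of them are outside $S$. So there are $x_1\in[x,2x]$ and a set $\cQ$ of at least $x^{1/3}$ good places outside $S$, with
$$x_1\le q_v\le x_1(1+x^{-1/2})\qquad(v\in\cQ).$$
Put $\ell=c_\alpha\log x_1$ and $\ell_v=c_\alpha\log q_v=\ell+O(x^{-1/2})$.

Let $\tau$ be the space
$$L^2\Big(P(F)\Big\bsl\Big(\prod_{v\in\cQ}P(F_v)\times G(\A^{\cQ})\Big)\Big),$$
formed with left Haar measures. The group $\prod_{v\in\cQ}P(F_v)$ acts unitarily by $\tau(p)f(g)=\delta_P(p)^{-1/2}f(gp)$. Let $\cH$ be the space of vectors fixed by all the groups $P(F_v)\cap K_v$. By the Iwasawa decomposition, $\cH$ is the space of functions in $L^2(P(F)\bsl G(\A))$ which are right invariant under $\prod_{v\in\cQ}K_v$.

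For $v\in\cQ$, the group $G_{F_v}$ is a central quotient of a split group $GL_n$, $Sp_n$ or $SO_n$. We may choose the identification so that $K_v$ and $P$ are standard. The group $P$ is defined by one Galois orbit of nodes of the Dynkin diagram. In types $B$, $C$ and $D$ it may therefore be taken to be the stabilizer of one isotropic subspace. The only exception occurs for triality, where $P$ can be the stabilizer of a flag of dimensions $1$ and $3$ in $F_v^8$. So Theorem \ref{t:local} applies to the pullback of $\tau|_{P(F_v)}$. Its operators act on $\cH$. Those at one place commute with those at another place, and with their adjoints.

The operator $T_\mu$, with all its degrees added up, is a normalized Hecke operator at $v$. Let $\lambda_1,\lambda_2$ be the eigenvalues of $\phi$. Under $G(F_v)$, the function $\phi$ generates an irreducible unramified representation. Its space of Iwahori-fixed vectors has dimension at most $w$ \cite{Cas}. By the Iwahori factorization, this space contains the functions
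$$\int_{U(\oo_v)}\phi(guz^j)\,du\qquad(j\ge0).$$
Those with $0\le j\le w$ are linearly dependent, which gives a polynomial $Q$ as in \S\ref{ss:local} with $Q(R)\phi=0$. Thus at each $v\in\cQ$ we have a set $\mathcal D_v$ with $D\phi=0$ pointwise for all $D\in\mathcal D_v$.

\subsubsection*{A bounded relation at each place}
Let $\mathbf D_v$ be the operator which sends $(f_j)_{|j|\le2d}$ to the family of all $(Df)_i$ with $D\in\mathcal D_v$ and $|i|\le d$. Let $\mathbf E$ be the projection of $\cH^{4d+1}$ which deletes the entry $f_0$. By Theorem \ref{t:local},
$$\Theta_v=\mathbf E+\mathbf D_v^*\mathbf D_v\gg1 .$$
So $\Theta_v^{-1}$ and $\Theta_v^{-1}\mathbf D_v^*$ have norm $O(1)$. Put $X_{v,0}=1$, and $X_{v,j}=-(\Theta_v^{-1})_{0j}$ for $0<|j|\le2d$. The zeroth entry of the identity $f=\Theta_v^{-1}\Theta_vf$ gives
\begin{equation}\label{e:relation}
\Big\|\sum_{|j|\le2d}X_{v,j}f_j\Big\|\ll\|\mathbf D_vf\| .
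\end{equation}
The $X_{v,j}$ lie in the $C^*$-algebra generated by the operators at $v$. They therefore satisfy the norm and commutation hypotheses of Lemma \ref{l:averaging}, with $B=2d$.

Put $\theta=e^{\kappa\ell}$. We fix $\delta$ so that $4Bc_\beta\delta\le1/4$ for every $\beta\in\Delta$. Then $\theta^{4B}\ll x^{1/4}$, which is small compared with $|\cQ|$.

\subsubsection*{The contradiction}
Let $\phi'$ be the function on $P(F)\bsl G(\A)$ which equals $\phi$ where $\hgt\le(1+c/2)t$, and is zero elsewhere. Let $0\le\omega\le1$ be a $1$-Lipschitz function on the real line, equal to $1$ on $[0,1/\delta]$ and supported in $[-1,1+1/\delta]$. Put
$$u_i=\omega(h-t-i\ell)\,\phi'\qquad(|i|\le2B).$$
Since $\epsilon$ is small, these functions are supported in $\Omega_\alpha$. So Lemma \ref{l:reduction} gives $\|u_i\|^2\le I(t+i\ell-1)$. We have $\ell\asymp t$. By (\ref{e:extremal}) and (\ref{e:center}), there is a constant $c'>0$ such that
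\begin{equation}\label{e:sizes}
\|u_0\|\gg1,\qquad\theta^i\|u_i\|\ll e^{-c'\sqrt t}\quad(i\ne0).
\end{equation}

Fix $v\in\cQ$ and $|i|\le B$, and put $f_j=\omega(h-t-i\ell-j\ell_v)\phi'$. Right translation by $p\in P(F_v)$ increases $h$ by $\ell_v\deg p$. Hence
$$(Df)_j=\omega(h-t-i\ell-j\ell_v)\,D\phi'\qquad(D\in\mathcal D_v).$$
Because $D\phi=0$, the function $D\phi'$ is the commutator of $D$ with the cutoff, applied to $\phi$. The scalars $\lambda_1,\lambda_2$ drop out of this commutator. The remaining coefficients of $D$ have total size $x^{O(1)}$, and its translations change $h$ and $\hgt$ by $O(\log x)$.

For small $\epsilon$, the vector $(Df)_j$ therefore involves only the values of $\phi$ on the part of $\Omega_\alpha$ where $\hgt\ge(1+c/4)t$. By Lemma \ref{l:reduction} and (\ref{e:extremal}),
$$\|\mathbf D_vf\|\ll x^{O(1)}e^{-\kappa ct/4}\ll x^{-1},$$
provided that $\epsilon$ is small enough in terms of $\delta$.

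The Lipschitz bound for $\omega$ and (\ref{e:extremal}) give $\|f_j-u_{i+j}\|\ll x^{-1/2}\theta^{2B}$. So (\ref{e:relation}) shows that the $u_i$ satisfy the hypothesis of Lemma \ref{l:averaging}, with $\varepsilon\ll x^{-1/2}\theta^{2B}$. That lemma and (\ref{e:sizes}) give
$$1\ll\|u_0\|\ll x^{-1/2}\theta^{3B}+e^{-c'\sqrt t}\ll x^{-1/4}+e^{-c'\sqrt t}.$$
This is impossible for large $t$. So (\ref{e:claim}) holds, and the bound of the theorem follows. The statement about limit measures follows because the sets $\{\hgt\le t\}$ are relatively compact. \qed

\subsection{Proof of Theorem \ref{t:classical}}

A Hecke--Maass cusp form for $SL(n,\Z)$ lifts to a cusp form on $PGL_n(\Q)\bsl PGL_n(\A)$ which is an eigenfunction at every prime. A unimodular lattice with a primitive vector of length $y$ has a representative $g$ with $\delta_P(g)=y^{-n}$. Here $P$ is the stabilizer of a line, and $\delta_P$ is extended by the Iwasawa decomposition.

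A Siegel eigenform $f$ of weight $k$ lifts to a cusp form $\phi$ on $Sp_{2n}(\Q)\bsl Sp_{2n}(\A)$ which is an eigenfunction at every prime, with $|\phi|^2=|f(Z)|^2(\det{\rm Im}\,Z)^k$. For the Siegel parabolic subgroup, $\delta_P=(\det{\rm Im}\,Z)^{(n+1)/2}$.

In both cases the set in question lies in $\{\hgt\ge c_n\log T\}$ for some $c_n>0$. We apply Theorem \ref{t:main} with $S$ empty. \qed

\end{document}
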